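\documentclass[12pt,a4paper]{article}
\usepackage{amsmath,amsthm,amssymb}
\numberwithin{equation}{section}
\newcommand{\R}{{\mathbb R}}
\newcommand{\A}{{\mathbb A}}
\newcommand{\Sp}{{\mathbb S}^2}
\newcommand{\Bb}{{\bf B}}
\newcommand{\Bg}{{\cal B}}
\newcommand{\Fg}{{\cal F}}
\newcommand{\Kg}{{\cal K}}
\newcommand{\Mg}{{\cal M}}
\newcommand{\Ng}{{\cal N}}
\newcommand{\Cs}{{\sf C}}
\newcommand{\Ss}{{\sf S}}
\newcommand{\lam}{\lambda}
\newcommand{\ep}{\varepsilon}
\newcommand{\s}{\sigma}
\newcommand{\w}{\omega}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}
\newcommand{\ax}{\langle x\rangle}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}

\title{On wave operators for Schr\"odinger operators with $L^{3/2}$ potentials in three dimensions}
\author{Claude}
\date{Autonomous unpublished manuscript}
\begin{document}
\allowdisplaybreaks
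\maketitle

\begin{abstract}
We prove that the wave operators for $H=-\Delta+V$ are bounded in $L^p(\R^3)$ for $6/5<p<6$ whenever $V$ is a real function in the scaling critical space $L^{3/2}(\R^3)$ and zero is neither an eigenvalue nor a resonance. No smallness, weight or smoothness is imposed on $V$, and the high energy parts are bounded without any spectral assumption. The exponents $6/5$ and $6$ are sharp: for generic $V$ in $L^{3/2}$, and even in $L^1\cap L^\infty$, the wave operators are unbounded for all $p<6/5$ and all $p>6$. For generic small potentials in the global Kato class they are bounded only for $p=2$.
\end{abstract}

\section{Introduction}

Let $V\in L^{3/2}(\R^3)$ be real and let $H=H_0+V$, $H_0=-\Delta$, be defined in $L^2(\R^3)$ as a sum of quadratic forms. Among the Lebesgue spaces $L^{3/2}$ is the critical one, since its norm is invariant under the scaling
\begin{equation}\label{scale}
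V(x)\mapsto h^2V(hx),\qquad h>0 .
\end{equation}
The wave operators
\[
W_\pm=\mathop{\mbox{s-lim}}_{t\to\pm\infty}e^{itH}e^{-itH_0}
\]
exist and are complete (\cite{IS}), and bounded Borel functions $f$ satisfy
\begin{equation}\label{inter}
f(H)P_{ac}(H)=W_\pm f(H_0)W_\pm^\ast .
\end{equation}
Hence $L^p$ bounds for $W_\pm$ carry estimates for the free Schr\"odinger, wave and Klein--Gordon equations over to $H$, all at once. Define
\[
\Ng=\{u\in \dot H^1(\R^3)\colon -\Delta u+Vu=0\}.
\]
The non-zero elements of $\Ng$ are the eigenfunctions and resonances at zero energy. The following is known in three dimensions.
\begin{enumerate}
\item[(a)] When $\Ng=\{0\}$, Yajima \cite{Y1} proved boundedness for $1\leq p\leq\infty$ under the condition $|V(x)|\leq C\ax^{-5-\ep}$. Beceanu and Schlag \cite{BS1}, correcting and developing \cite{Be}, relaxed this to $\ax^{1+\ep}V\in L^2$. In \cite{BS2} they treat potentials which are small in a certain scaling invariant norm.
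\item[(b)] When $\Ng\neq\{0\}$ and $V$ decays fast, $W_\pm$ are bounded for $1<p<3$ but in general not for $p\geq3$ (\cite{Y2}). The cases $p=1$ and $p=\infty$ were settled by Yajima \cite{Y3} and by Cheng, Miao and Yao \cite{CMY}.
\item[(c)] The potentials $a|x|^{-2}$, for which the variables separate, are treated in \cite{MSZ}.
\end{enumerate}

It is suggested in \cite{Y3} that the decay assumed there is more than necessary. Indeed, the $L^2$ theory needs only $V\in L^{3/2}$. Also, the $L^1$--$L^\infty$ dispersive estimate holds, in the absence of eigenvalues and resonances on $[0,\infty)$, for all $V$ in the closure $\Kg_0$ of $C_0^\infty$ in the global Kato norm
\[
\|V\|_{\Kg}=\sup_y\int_{\R^3}\frac{|V(x)|}{|x-y|}\,dx
\]
(\cite{RS,BG}). In this paper we determine what happens to the wave operators in these two classes. To our knowledge, no bound with $p\neq2$ has been obtained before from unweighted integrability of $V$ alone.

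\begin{theorem}\label{th1}
Let $V\in L^{3/2}(\R^3)$ be real and let $6/5<p<6$.
\begin{enumerate}
\item[{\rm(1)}] If $\Ng=\{0\}$, then $W_\pm$ are bounded in $L^p(\R^3)$.
\item[{\rm(2)}] Whatever $\Ng$ is, $W_\pm\Psi(H_0)$ are bounded in $L^p(\R^3)$ for every $\Psi\in C^\infty(\R)$ which vanishes near $0$ and equals $1$ near infinity.
\end{enumerate}
\end{theorem}

We call a property {\it generic} if it holds on a dense $G_\delta$ set of real potentials.

\begin{theorem}\label{th2}
{\rm(1)} For generic $V\in L^{3/2}$, and for generic $V\in L^1\cap L^\infty$, $W_\pm$ are unbounded in $L^p$ for every $p\notin[6/5,6]$.

\noindent
{\rm(2)} For generic $V$ in the open unit ball of $\Kg_0$, $W_\pm$ are unbounded in $L^p$ for every $p\neq2$.
\end{theorem}

Small potentials have $\Ng=\{0\}$. So the range in Theorem \ref{th1} is sharp up to its end points, and no assumption of the form $V\in L^{q_1}\cap L^{q_2}$ gives a range larger than $[6/5,6]$. The potentials of Theorem \ref{th2} (2) satisfy the dispersive estimate although their wave operators have no $L^p$ bound for $p\neq2$. By (b), the condition $\Ng=\{0\}$ cannot be removed from Theorem \ref{th1} (1). Under this condition (\ref{inter}) gives, for example,
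\[
\|e^{-itH}P_{ac}(H)f\|_{p'}\leq C|t|^{-3(\frac1p-\frac12)}\|f\|_p,\qquad 6/5<p\leq2 .
\]
We leave open the end points $p=6/5$ and $p=6$, and the low energy part when $\Ng\neq\{0\}$.

Theorem \ref{th2} comes from a plane wave which runs along a row of small scatterers (Section 3). Locating the failure in the first Born term and concluding by a category argument is the strategy of \cite{GV,EGG}, whose examples exploit lack of smoothness in dimensions above three. For Theorem \ref{th1} we interpolate in the potential. Form bounded potentials give an $L^2$ bound (Section 2), and summable superpositions of $L^2$ blocks of arbitrary centres and radii give $L^q$ bounds for $1<q<\infty$ (Section 4). Every $V\in L^{3/2}$ is a geometric mean of potentials of these two kinds, with any weight $\theta<2/3$ on the second (Section 5). This produces the exponents $6/5$ and $6$. Large potentials are handled by the Wiener algebra method of Beceanu and Goldberg \cite{BG}.

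The pairing $\la f,g\ra=\int fg\,dx$ is bilinear. $B(c,r)$ is the ball of centre $c$ and radius $r$, and $\chi_E$ is the indicator function of $E$. We put $|D|=H_0^{1/2}$, $\Cs(t)=\cos(t|D|)$ and $\Ss(t)=\sin(t|D|)/|D|$. For $t>0$, $\Ss(t)f(z)$ is $t$ times the mean of $f$ over the sphere $|x-z|=t$.

\section{Reduction to the stationary operators}

Since $W_+f=\overline{W_-\overline f}$, it is enough to study $W=W_-$. We write $W(V)$ when the potential varies. For $\lam\in\R$ let
\[
G_0(\lam)f(x)=\int_{\R^3}\frac{e^{i\lam|x-y|}}{4\pi|x-y|}f(y)\,dy=\int_0^\infty e^{i\lam t}\Ss(t)f(x)\,dt .
\]
We need complex potentials. Let $\Fg$ be the space of functions $V$ for which
\[
\int|V||u|^2dx\leq C\int|\nabla u|^2dx,\qquad u\in \dot H^1,
\]
and let $\|V\|_\Fg$ be the least such $C$. Sobolev's inequality and Schur's test give $\|V\|_\Fg\leq C\|V\|_{3/2}$ and $\|V\|_\Fg\leq\|V\|_\Kg/4\pi$. The kernel of the free resolvent is dominated in modulus by that of $G_0(0)$. Therefore
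\begin{gather}
\big\||V_1|^{\frac12}G_0(\lam)|V_2|^{\frac12}\big\|_{\Bb(L^2)}\leq\|V_1\|_\Fg^{\frac12}\|V_2\|_\Fg^{\frac12},\label{bs}\\
\int_\R\big\||V|^{\frac12}G_0(\lam)f\big\|_2^2\,|\lam|\,d\lam\leq C\|V\|_\Fg\|f\|_2^2,\label{smooth}
\end{gather}
the second by Kato's theorem on smooth operators (\cite{Ka}).

Write $V\in\Fg$ as $V=vbv$ with $v\geq0$, $v^2\in\Fg$ and $b\in L^\infty$. Whenever the inverse exists in $\Bb(L^2)$, set
\[
T_V(\lam)=vb\,\big(1+vG_0(\lam)vb\big)^{-1}v .
\]
This is a symmetric bilinear form on the functions $u$ with $vu\in L^2$. We may compare any factorization with the one in which $v=|V|^{1/2}$ by means of $(1+AB)^{-1}=1-A(1+BA)^{-1}B$. It follows that neither the existence of the inverse nor $T_V(\lam)$ depends on the factorization. Moreover the norm of either inverse is bounded in terms of the other, $\|v^2\|_\Fg$ and $\|b\|_\infty$.

Fix $0\leq\varphi\in C_0^\infty((1/2,2))$ such that the functions $\varphi_k(\lam)=\varphi(2^{-k}\lam)$, $k\in{\mathbb Z}$, add up to $1$ on $(0,\infty)$. For $k_0\in{\mathbb Z}\cup\{-\infty\}$ put
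\[
F=\sum_{k\geq k_0}\varphi_k,\qquad I=[2^{k_0-1},\infty),
\]
so that $F=1$ and $I=[0,\infty)$ if $k_0=-\infty$. We say that $V$ is {\it regular on} $I$ if, with $v=|V|^{1/2}$, the inverse exists for all $\lam\in I$ and
\[
M(V)=\sup_{\lam\in I}\big\|(1+vG_0(\lam)vb)^{-1}\big\|_{\Bb(L^2)}<\infty .
\]
In this case we define, for $\s,\tau\in\{+,-\}$,
\begin{equation}\label{defZ}
\la Z_V^{\s\tau}f,g\ra=\int_0^\infty\la T_V(\lam)G_0(\tau\lam)f,\,G_0(\s\lam)g\ra F(\lam)\lam\,d\lam .
\end{equation}
By (\ref{smooth}) these operators are bounded in $L^2$. The transpose of $Z_V^{\s\tau}$ is $Z_V^{\tau\s}$. We write $Z_V$ for any one of the four.

Let $V\in L^{3/2}$ be real and $v=|V|^{1/2}$. Then $vG_0(\lam)v$ is compact, is norm continuous in $\lam$, and tends to $0$ as $\lam\to\infty$. The operator $H$ has no positive eigenvalues (\cite{IJ}). Consequently $(H-E-i\ep)^{-1}$ is bounded from $L^{6/5}$ to $L^6$ uniformly for $0<\ep\leq1$ and $E$ in compact subsets of $(0,\infty)$ (\cite{IS}). By the resolvent identity, $V$ is regular on $I$ for every finite $k_0$. By the Fredholm alternative it is regular on $[0,\infty)$ if $\Ng=\{0\}$. In either case the stationary formula of smooth scattering theory (\cite{Ka,Yaf}) reads
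\begin{equation}\label{stat}
WF(|D|)=F(|D|)-\frac1{\pi i}\big(Z_V^{++}-Z_V^{+-}\big).
\end{equation}
It also holds, with $F=1$, for real $V\in\Kg_0$ with $\|V\|_\Kg<1$, by \cite{Ka}. The operators $F(|D|)$ and $\Psi(H_0)$ are bounded in every $L^p$, and $\Psi(H_0)=F(|D|)\Psi(H_0)$ for a suitable finite $k_0$. So Theorem \ref{th1} is reduced to the following proposition, which is proved in Section 5.

\begin{proposition}\label{main}
If $V\in L^{3/2}$ is regular on $I$, then $Z_V$ is bounded in $L^p$ for $6/5<p<6$.
\end{proposition}

\subsection{Dependence of $Z_V$ on the potential}

\begin{lemma}\label{stab}
Let $V\in\Fg$ be regular on $I$. There are $\delta>0$ and $C$ such that the following holds for every $U\geq0$ with $\|U\|_\Fg\leq\delta$.
\begin{enumerate}
\item[{\rm(1)}] If $|V'-V|\leq U$, then $V'$ is regular on $I$, $M(V')\leq C$ and
\[
\|Z_{V'}-Z_V\|_{\Bb(L^2)}\leq C\|V'-V\|_\Fg .
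\]
\item[{\rm(2)}] Let $V_z(x)$ be entire in $z$ for each $x$, with $|V_z-V|\leq U$ for $0\leq{\rm Re}\,z\leq1$. Then, for $f,g\in L^2$, $\la Z_{V_z}f,g\ra$ is bounded and continuous on this strip and analytic in its interior.
\end{enumerate}
\end{lemma}

\begin{proof}
Take $v^2=|V|+U/\delta$ and write $V=vbv$, $V'=vb'v$. Then $\|v^2\|_\Fg\leq\|V\|_\Fg+1$, $|b|\leq1$ and $|b'-b|\leq\delta$. Thus $vG_0v$ and $(1+vG_0vb)^{-1}$ are bounded on $I$ independently of $U$ and $\delta$. For small $\delta$, the Neumann series of $(1+vG_0vb')^{-1}$ in powers of $b'-b$ converges uniformly on $I$. With (\ref{smooth}) this gives $M(V')\leq C$ and $\|Z_{V'}-Z_V\|\leq C\|b'-b\|_\infty$. For the particular choice $U=\delta|V'-V|/\|V'-V\|_\Fg$ we have $|b'-b|\leq\|V'-V\|_\Fg$, and (1) follows.

In (2), multiplication by $b_z=V_z/v^2$ is strongly continuous on the strip and analytic inside. The same is true of the Neumann series, and we apply dominated convergence in (\ref{defZ}).
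\end{proof}

\section{$L^p$-unboundedness for $p<6/5$ and $p>6$}

Let $e_1=(1,0,0)$ and $B_j=B(je_1,1/2)$.

\begin{lemma}\label{row}
There is $c>0$ with the following property. For each large integer $J$ there are signs $\ep_j=\pm1$ such that $U_J=\sum_{j=J}^{2J}\ep_j\chi_{B_j}$ satisfies
\[
\|W(hU_J)-1\|_{\Bb(L^p)}\geq c\,hJ^{|\frac2p-1|}
\]
for $1<p<\infty$ and $0<h\leq c(\log J)^{-2}$.
\end{lemma}

\begin{proof}
(1) For any choice of signs, $\|U_J\|_\Kg\leq C\log J$. By (\ref{bs}), (\ref{smooth}) and (\ref{stat}),
\begin{equation}\label{born}
W(hU_J)=1+hW_1+O(h^2\log^2J)\quad\mbox{in }\Bb(L^2),
\end{equation}
where
\[
\la W_1f,g\ra=-\frac1\pi\int_0^\infty\la U_JE(\lam),G_0(\lam)g\ra\,d\lam
\]
and $E(\lam)=-i\lam(G_0(\lam)-G_0(-\lam))f=\int_\R e^{i\lam t}\Cs(t)f\,dt$. As $W(hU_J)$ is an isometry for all small $h$, we have $W_1^\ast=-W_1$. For real $f,g\in C_0^\infty$ the function $E(\lam)$ is real and even. So the real part of the integral is half the integral over $\R$, and Parseval's formula gives
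\[
{\rm Re}\,W_1f=-\sum_{j=J}^{2J}\ep_jF_j,\qquad
F_j(x)=\int_{B_j}\frac{(\Cs(|x-z|)f)(z)}{4\pi|x-z|}\,dz .
\]

\noindent
(2) Write $x=(x_1,x')$ and take $f(x)=f_1(x_1)\eta(x'/\ell)$ with $\ell=AJ^{1/2}$. Here $0\leq f_1\in C_0^\infty(\R)$ equals $1$ on $[-2,2]$, $\eta\in C_0^\infty(\R^2)$ is real and equals $1$ on the unit disc, and $A\geq1$ is a constant to be fixed. For $|z'|\leq1$ and $t>0$,
\[
\Ss(t)f(z)=\frac12\int_{-t}^tf_1(z_1-\mu)\,m(t^2-\mu^2)\,d\mu ,
\]
where $m(\rho^2)$ is the mean of $\eta(\cdot/\ell)$ over the circle of centre $z'$ and radius $\rho$. We have $m(0)=1$, and $|m'|\leq\ell^{-2}\|\Delta\eta\|_\infty/4$ by the divergence theorem. Hence
\[
\Cs(t)f(z)\geq\tfrac12f_1(z_1-t)-Ct\ell^{-2}.
\]
Fix $A$ so large that the last term is at most $1/4$ for $t\leq3J$.

Let $\Omega=B(2Je_1,2J)\setminus B(Je_1,J)$. For $x\in\Omega$ there is, by continuity, $s\in[J,2J]$ with $|x-se_1|=s$. If $j$ is an integer nearest to $s$ and $z\in B_j$, then $\big||x-z|-z_1\big|\leq2$ and $|x-z|\leq3J$. Thus $\max_jF_j\geq c/J$ on $\Omega$. The average of $|\sum\ep_jF_j(x)|$ over all choices of signs is at least $\max_j|F_j(x)|$. Therefore some choice gives
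\[
\|W_1f\|_{L^1(\Omega)}\geq cJ^2 .
\]

\noindent
(3) We have $\|f\|_p\leq CJ^{1/p}$ and $|\Omega|\leq CJ^3$. So the remainder in (\ref{born}) and its adjoint, applied to $f$, have $L^1(\Omega)$ norms at most $Ch^2J^2\log^2J$. If $h\log^2J$ is small, both $(W-1)f$ and $(W^\ast-1)f$ have $L^1(\Omega)$ norms at least $chJ^2$. By H\"older's inequality their $L^p$ norms are at least $chJ^{3/p-1}$. This proves the lemma for $p\leq2$ and, by duality, for $p\geq2$.
\end{proof}

\paragraph{Completion of the proof of Theorem \ref{th2}.}
Let $X$ be the real space $L^{3/2}$ or $L^1\cap L^\infty$, with $p\notin[6/5,6]$, or the open unit ball of real $\Kg_0$, with $p\neq2$. Let $n_p(V)=\|W(V)\|_{\Bb(L^p)}\leq\infty$. It is invariant under translations of $V$ and under (\ref{scale}). By interpolation with $L^2$ it is enough to consider countably many $p\in(1,\infty)$. By Baire's theorem we then need only show that $\{V\in X\colon n_p(V)>N\}$ is open and dense for each $N$.

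We may compute $n_p(V)$ by testing on $f,g$ with Fourier transforms in $C_0^\infty(\R^3\setminus\{0\})$. For these, $\la W(V)f,g\ra$ is continuous on $X$ by (\ref{stat}) and Lemma \ref{stab}. Hence the set is open.

Next, there are bounded, compactly supported $U$ with arbitrarily small norm in $X$ and $n_p(U)>N$. In the Kato class, take $U=c(\log J)^{-2}U_J$ with $J$ large. In the other two cases take
\[
U(x)=\ep\,U_J(J^{1/3}x).
\]
Then $|U|\leq\ep$, and the support of $U$ has measure at most $1$. Also $U$ is obtained from $\ep J^{-2/3}U_J$ by (\ref{scale}), so that
\[
n_p(U)\geq c\,\ep J^{|\frac2p-1|-\frac23}-1\to\infty\qquad(J\to\infty).
\]

Finally let $V\in X\cap L^2$; such $V$ are dense in $X$. Put $V_y=V(\cdot+y)+U$. For Schwartz functions $f$ and $t<0$, Cook's estimate gives
\[
\big\|W(V_y)f-e^{it(H_0+V_y)}e^{-itH_0}f\big\|_2\leq C\|V_y\|_2\|f\|_1|t|^{-1/2},
\]
and $\|V_y\|_2$ is bounded. As $|y|\to\infty$, $H_0+V_y$ converges to $H_0+U$ on the common core $C_0^\infty$, so the unitary groups converge strongly. Therefore $W(V_y)\to W(U)$ strongly, and $n_p(V+U(\cdot-y))=n_p(V_y)>N$ for large $|y|$. This proves the density. \qed

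\section{Contribution of blocks}

A {\it block of radius} $r$ is a function $a$ supported in some ball $B(c,r)$ with $\|a\|_2\leq r^{-1/2}$. By H\"older's inequality,
\[
\|a\|_1\leq Cr,\qquad\|a\|_{3/2}+\|a\|_\Kg\leq C .
\]
Let $\Bg$ be the space of sums $V=\sum c_ja_j$ of blocks with $\sum|c_j|<\infty$, normed by the infimum of $\sum|c_j|$. Its norm dominates those of $L^{3/2}$, $\Kg$ and $\Fg$. It is stable under multiplication by bounded functions, and $C_0^\infty$ is dense in it. This section proves the following.

\begin{proposition}\label{block}
Let $V_\ast\in\Bg$ be regular on $I$ and let $1<q<\infty$. Then $\|Z_V\|_{\Bb(L^q)}$ is bounded for $V$ in a neighbourhood of $V_\ast$ in $\Bg$.
\end{proposition}

\subsection{Free waves on a light cone}

Multiple scattering delays a wave by an arbitrary time $\rho$, so we need a trace estimate on the light cone with vertex $(\rho,0)$. For $\rho=0$ identities of this kind follow from the Radon transform; see Rakesh and Yuan \cite{RY}. For $\rho\neq0$ horospheres take the place of planes.

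We use the Plancherel theorem for hyperbolic $3$-space (\cite{He}, Chapter III, \S1). Put $Q(x)=1-|x|^2$ and $\Pi(x,\w)=|x-\w|^2/Q(x)$ for $\w\in\Sp$. The theorem says that, with an absolute constant $c_0$,
\begin{equation}\label{helg}
\int_{\Sp}\int_\R\left|\int|\Pi(x,\w)|^{-1-i\mu}h(x)\frac{dx}{|Q(x)|^3}\right|^2\mu^2\,d\mu\,d\w=c_0\int|h(x)|^2\frac{dx}{|Q(x)|^3}
\end{equation}
for $h\in C_0^\infty(\{|x|<1\})$. It also holds for $h\in C_0^\infty(\{|x|>1\})$, because the inversion $x\mapsto x/|x|^2$ preserves both $|\Pi|$ and $|Q|^{-3}dx$.

\begin{lemma}\label{trace}
Let $\rho\neq0$ and let $g\in C_0^\infty(\R^3)$ vanish near the sphere $|x|=|\rho|$. Then
\[
\sum_\pm\int_{\R^3}\frac{|(\Cs(\rho\pm|z|)g)(z)|^2}{|z|\,\big|\rho\pm|z|\big|}\,dz\leq C\int_{\R^3}\frac{|g(x)|^2}{\big||x|^2-\rho^2\big|}\,dx .
\]
\end{lemma}

\begin{proof}
By scaling, and since $\Cs(t)$ is even in $t$, we may take $\rho=-1$. The left side is then
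\begin{equation}\label{lhs}
\int_{\Sp}\int_\R|(\Cs(s-1)g)(s\w)|^2\frac{|s|}{|s-1|}\,ds\,d\w .
\end{equation}
The kernel of $\Cs(t)$ is $\pi^{-1}|t|\,\delta'(t^2-|x-z|^2)$ for $t\neq0$. With $\xi=(1-s)/s$ we have
\[
(s-1)^2-|x-s\w|^2=sQ(x)\big(\xi-\Pi(x,\w)\big).
\]
The function $\Pi(\cdot,\w)$ has no zeros or critical points off the unit sphere. By the homogeneity of $\delta'$,
\[
|(\Cs(s-1)g)(s\w)|=\frac{|s-1|}{\pi s^2}|\partial_\xi P(\xi,\w)|,\qquad
P(\xi,\w)=\int\delta(\xi-\Pi(x,\w))\frac{g(x)\,dx}{Q(x)|Q(x)|},
\]
and $P(\cdot,\w)\in C_0^\infty(\R\setminus\{0\})$. Since $|d\xi|=s^{-2}ds$, (\ref{lhs}) equals
\[
\frac1{\pi^2}\int_{\Sp}\int_\R|\xi\partial_\xi P|^2\frac{d\xi}{|\xi|}\,d\w .
\]
The half lines $\pm\xi>0$ correspond to the regions $\pm Q>0$, and
\[
\int_{\pm\xi>0}P(\xi,\w)|\xi|^{-i\mu}\frac{d\xi}{|\xi|}=\int_{\pm Q>0}|\Pi(x,\w)|^{-1-i\mu}\,Q(x)g(x)\frac{dx}{|Q(x)|^3}.
\]
Apply the Plancherel theorem for the Mellin transform, and then (\ref{helg}) with $h=Qg$ in each region.
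\end{proof}

Fix an even $\psi\in C_0^\infty((-1/2,1/2))$ with $\psi\geq0$, $\psi\not\equiv0$. Then $\hat\psi(\lam)=\int e^{i\lam t}\psi(t)dt$ is positive on $[-2,2]$. In the next two lemmas $\|g\|_\infty\leq1$ and
\begin{equation}\label{Gam}
\Gamma(t,z)=\int_{\R^3}\frac{\psi'(t-|x-z|)}{4\pi|x-z|}\,g(x)\,dx .
\end{equation}
Clearly
\begin{equation}\label{triv}
|\Gamma(t,z)|\leq C(1+|t|).
\end{equation}

\begin{lemma}\label{cone}
Let $B=B(c,r)$, $r\geq1$, $d=|c|+r$ and $\rho\in\R$. Then
\[
\int_B|\Gamma(\rho\pm|z|,z)|^2dz\leq Cr\log(2+r)\,(|\rho|+d)^2 .
\]
\end{lemma}

\begin{proof}
Put $t(z)=\rho\pm|z|$, $T=|\rho|+d$ and $\Lambda=2d/r$, so that $2\leq\Lambda\leq2d$. Bipolar coordinates show that, for $h\geq0$ and $y\neq0$,
\begin{equation}\label{bip}
\int_{\R^3}h(|x|,|x-y|)\,dx\leq\frac{2\pi}{|y|}\int_0^\infty\!\!\int_0^\infty h(r_1,r_2)\,r_1r_2\,dr_1dr_2 .
\end{equation}
For $z\in B$, $\Gamma(t(z),z)$ involves only the values of $g$ on
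\[
\Sigma=\big\{x\colon\big||x-c|-t(c)\big|\leq3r,\ \ \big||x|-|\rho|\big|\leq3d\big\}.
\]
On $\Sigma$ both $|x|$ and $|x-c|$ are at most $3T$. Let $\Sigma_1$ be the part of $\Sigma$ where $\big||x|-|\rho|\big|\leq\Lambda$, and let $\Sigma_2$ be the rest. Define $\Gamma_j$ by (\ref{Gam}) with $g_j=\chi_{\Sigma_j}g$ in place of $g$.

\noindent
(1) By (\ref{bip}) with $y=z$ we have $|\Gamma_1(t(z),z)|\leq C\Lambda T/|z|$. Since $\int_B|z|^{-2}dz\leq Cr^3d^{-2}$, the contribution of $\Gamma_1$ is at most $CrT^2$.

\noindent
(2) For smooth $g$, integration by parts gives
\[
\Gamma(t,z)=\int_0^\infty\psi(t-t')\,\Cs(t')g(z)\,dt' .
\]
Hence $|\Gamma(t(z),z)|\leq\int\psi(s)|(\Cs(\rho-s\pm|z|)g)(z)|\,ds$. For $|s|\leq1/2$ we have $|z|\,\big|\rho-s\pm|z|\big|\leq2dT$ on $B$, and
\[
\big||x|^2-(\rho-s)^2\big|\geq\tfrac12|x|\,\big||x|-|\rho|\big|\quad\mbox{on }\Sigma_2 .
\]
The set $\Sigma_2$ is at distance at least $1$ from the spheres $|x|=|\rho-s|$. We may therefore apply Lemma \ref{trace} to mollifications of $g_2$ and pass to the limit. This gives
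\[
\int_B|\Gamma_2(t(z),z)|^2dz\leq C\,d\,T\int_{\Sigma_2}\frac{dx}{|x|\,\big||x|-|\rho|\big|}.
\]
On $\Sigma_2$ the quantity $\big||x|-|\rho|\big|$ lies between $2d/r$ and $3d$. If $|c|\leq r$, then $d\leq2r$, and polar coordinates bound the last integral by $CT\log(2+r)$. If $|c|>r$, then $d\leq2|c|$, and (\ref{bip}) with $y=c$ bounds it by $C|c|^{-1}rT\log(2+r)$. The lemma follows in both cases.
\end{proof}

\begin{lemma}\label{delay}
Let $a$ be a block of radius $r$ and $L=\log(2+r)$. There is a function $N$, depending only on $a$, such that $0\leq N\leq C$,
\begin{equation}\label{N}
\int|V(w)|N(w)\,dw\leq CL\|V\|_\Kg
\end{equation}
for all $V$, and
\begin{equation}\label{del}
\int\frac{|a(z)|}{|z-w|}\,|\Gamma(\rho\pm|z-w|,z)|\,dz\leq CL\big(1+|\rho|N(w)\big)
\end{equation}
for all $w\in\R^3$ and $\rho\in\R$.
\end{lemma}

\begin{proof}
If $r\leq1$, take $N(w)=\int|a(z)||z-w|^{-1}dz$ and use (\ref{triv}).

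Let $r>1$ and let $c$ be the centre of the block. For $|w-c|\geq2r$ put $N(w)=|w-c|^{-1}$. Here (\ref{del}) follows from Schwarz's inequality and Lemma \ref{cone}, with the origin moved to $w$. This region contributes at most $\|V\|_\Kg$ to (\ref{N}).

For $|w-c|<2r$ put
\[
N(w)=\sum_RR^{-1/2}\|a\|_{L^2(B(w,R))},
\]
where $R=1,2,4,\dots$ and $R\leq6r$. Lemma \ref{cone} for the ball $B(w,R)$ shows that, for $R\geq2$, the shell $R/2<|z-w|\leq R$ contributes at most
\[
CL\,\|a\|_{L^2(B(w,R))}\big(R^{1/2}+|\rho|R^{-1/2}\big)
\]
to (\ref{del}). By (\ref{triv}) the same bound, with $R=1$, holds for $|z-w|\leq1$. Summing over $R$ gives (\ref{del}). Finally $\int_{B(y,R)}|V|\leq R\|V\|_\Kg$ for every ball, so Schwarz's inequality and Fubini's theorem give
\[
\int_{B(c,2r)}|V(w)|\,\|a\|_{L^2(B(w,R))}\,dw\leq(2r\|V\|_\Kg)^{\frac12}\big(R\|V\|_\Kg\|a\|_2^2\big)^{\frac12}\leq(2R)^{\frac12}\|V\|_\Kg .
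\]
There are at most $CL$ values of $R$, and (\ref{N}) follows.
\end{proof}

\subsection{The inverse of $1+VG_0(\lam)$}

Let $\A$ be the Wiener algebra of functions $m(\lam)=\int e^{i\lam\rho}\check m(\rho)d\rho$, with $\|m\|_\A=\|\check m\|_1$. This norm is unchanged by translations, dilations and multiplication by $e^{i\lam\rho}$. Let $\Mg$ be the Banach algebra, under composition, of kernels $R(\lam;x,y)$ with
\[
\|R\|_\Mg=\mathop{\rm ess\,sup}_y\int\|R(\cdot\,;x,y)\|_\A\,dx<\infty .
\]
Such a kernel acts boundedly on $L^1(\R^3;\A)$, and its transpose $R^t$ acts boundedly on $L^\infty(\R^3;\A)$. For $m\in\A$,
\begin{equation}\label{mK}
\|m(\lam)VG_0(\pm\lam)\|_\Mg\leq\|m\|_\A\|V\|_\Kg .
\end{equation}
The next lemma is a localized form of the Wiener theorem of \cite{BG}. We include a proof since we need complex potentials and uniformity.

\begin{lemma}\label{wiener}
Let $V_\ast\in\Bg$ be regular on $I$. There is $C$ such that, for all $V$ near $V_\ast$ in $\Bg$ and all integers $k\geq k_0$,
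\[
(1+VG_0(\lam))^{-1}=1+R_k(\lam)\ \mbox{ in }\Bb(L^1),\qquad2^{k-1}\leq\lam\leq2^{k+1},
\]
with some $R_k\in\Mg$ satisfying $\|R_k\|_\Mg\leq C$.
\end{lemma}

\begin{proof}
Write $V_\ast=V_0+V_1$ with $V_0\in C_0^\infty$ and $\|V_1\|_\Kg$ as small as needed.

\noindent
(1) Let $\lam_0\in I$. The operator $V_\ast G_0(\lam_0)$ is compact in $L^1$, being a norm limit of the compact operators $V_0G_0(\lam_0)$. Suppose that $u\in L^\infty$ and $u+G_0(\lam_0)V_\ast u=0$. Then $u=-\sum_{j\geq0}(-G_0V_1)^jG_0V_0u$, so $|V_\ast|^{1/2}u\in L^2$ by (\ref{bs}). Regularity gives $|V_\ast|^{1/2}u=0$, and hence $u=0$. By the Fredholm alternative, $S=(1+V_\ast G_0(\lam_0))^{-1}$ exists in $\Bb(L^1)$. The operator $S-1=-SV_\ast G_0(\lam_0)$ has a kernel in $L^\infty_yL^1_x$. Thus composition with $S$ on either side is bounded in $\Mg$.

\noindent
(2) Let $\eta\in C_0^\infty(\R)$ equal $1$ on $[-1,1]$, and put $\eta_\ep(\lam)=\eta((\lam-\lam_0)/\ep)$. Then $\|\eta_\ep(\lam)(e^{i\lam\rho}-e^{i\lam_0\rho})\|_\A\leq C\min(1,\ep|\rho|)$. So $E=\eta_\ep(\lam)(VG_0(\lam)-V_\ast G_0(\lam_0))$ satisfies
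\[
\|E\|_\Mg\leq C\big(\|V-V_\ast\|_\Kg+\|V_1\|_\Kg+\ep\|V_0\|_1\big).
\]
Choosing first $V_0$, then $\ep$ and the neighbourhood of $V_\ast$, we make $\|SE\|_\Mg\leq1/2$. For $|\lam-\lam_0|\leq\ep$,
\[
(1+VG_0(\lam))^{-1}-1=\eta_\ep(S-1)+\sum_{j\geq1}(-SE)^jS,
\]
and the right side is bounded in $\Mg$. For any fixed $k_1$, a finite partition of unity on $I\cap[0,2^{k_1+1}]$ now gives a single kernel which serves as $R_k$ for all $k\leq k_1$.

\noindent
(3) Let $\zeta\in C_0^\infty((1/4,4))$ equal $1$ on $[1/2,2]$, and put $\zeta_k=\zeta(2^{-k}\cdot)$. Let $K(\lam;x,y)$ be $e^{-i\lam|y|}$ times the kernel of $(V_0G_0(\lam))^4$. The functions $V_0G_0(\lam)(\cdot,y)$ are bounded in $L^2$ uniformly in $y$ and $\lam$. Also $\|\chi_BG_0(\lam)\chi_B\|_{\Bb(L^2)}\leq C/\lam$ for a fixed ball $B$ (\cite{Ag}). Hence $|K|\leq C\lam^{-2}|V_0(x)|$. The phase in the integral defining $K$ is $\lam$ times a bounded function, so $|\partial_\lam K|\leq C|V_0(x)|$. The inequality $\|m\|_\A^2\leq C\|m\|_2\|m'\|_2$ gives
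\[
\|(\zeta_kV_0G_0)^4\|_\Mg\leq C2^{-k/2},\qquad k\geq0,
\]
with $C$ depending on $V_0$. By (\ref{mK}) there is therefore $k_1$ such that $\|(\zeta_kVG_0)^4\|_\Mg\leq1/2$ for $k>k_1$ and $V$ near $V_\ast$. For these $k$ take $R_k=\sum_{j\geq1}(-\zeta_kVG_0)^j$.
\end{proof}

\paragraph{Completion of the proof of Proposition \ref{block}.}
Take a bounded open neighbourhood of $V_\ast$ on which Lemmas \ref{stab} (1) and \ref{wiener} apply. By Lemma \ref{stab} the map $V\mapsto Z_V\in\Bb(L^2)$ is continuous there. So it suffices to prove a uniform bound for $V\in C_0^\infty$ in this neighbourhood. By transposition we may assume $1<q\leq2$.

For $f,g\in C_0^\infty$ and $\lam\in I$ put
\begin{equation}\label{u}
u(\lam)=(1+G_0(\lam)V)^{-1}G_0(\tau\lam)f=G_0(\tau\lam)f-G_0(\lam)Vu(\lam).
\end{equation}
This function is smooth in $\lam$, and $Vu(\lam)=T_V(\lam)G_0(\tau\lam)f$. For a block $a$ of radius $r$ and $k\geq k_0$ define
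\[
\la Z_{k,a}f,g\ra=\int\la a\,u(\lam),G_0(\s\lam)g\ra\,\varphi_k(\lam)\lam\,d\lam .
\]
We shall prove that
\begin{align}
\|Z_{k,a}\|_{\Bb(L^2)}&\leq C\min\big(2^kr,(2^kr)^{-1}\big)^{1/8},\label{L2}\\
\|Z_{k,a}\|_{\Bb(L^1)}&\leq C\log^2(2+2^kr).\label{L1}
\end{align}
The Riesz--Thorin theorem then gives $\sum_k\|Z_{k,a}\|_{\Bb(L^q)}\leq C$ for $1<q\leq2$. If $V=\sum c_ja_j$, then $Z_V=\sum_{j,k}c_jZ_{k,a_j}$, and the proposition follows.

A dilation, with (\ref{scale}), replaces $k$ by $0$ and $a$ by a block of radius $2^kr$. It preserves $\|V\|_\Kg$, $\|V\|_\Fg$, the bounds for the inverses and the operator norms. So we may assume $k=0$.

\noindent
(1) {\it Proof of} (\ref{L2}). By (\ref{u}), (\ref{bs}) and (\ref{smooth}),
\[
\int_{1/2}^2\big\||a|^{\frac12}u(\lam)\big\|_2^2\,d\lam\leq C\|f\|_2^2 .
\]
It remains to show that
\begin{equation}\label{gain}
\int_{1/2}^2\big\||a|^{\frac12}G_0(\s\lam)g\big\|_2^2\,d\lam\leq C\min(r,r^{-1/4})\|g\|_2^2 .
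\end{equation}
For each $z$, Plancherel's theorem gives
\[
\int_\R|G_0(\lam)g(z)|^2d\lam=2\pi\int_0^\infty|\Ss(t)g(z)|^2dt\leq C\|g\|_2^2 .
\]
As $\|a\|_1\leq Cr$, this proves (\ref{gain}) for $r\leq1$. Let $r>1$, and let $B=B(c,r)$ contain the support of $a$. By Huygens' principle, $\Cs(t)g$ on $B$ depends only on $g$ in the shell $\big||x-c|-t\big|\leq2r$. Hence
\[
\int_\R\|\chi_BG_0(\lam)g\|_2^2\,\lam^2d\lam=2\pi\int_0^\infty\|\chi_B\Cs(t)g\|_2^2\,dt\leq Cr\|g\|_2^2 .
\]
This handles the part of $a$ where $|a|\leq r^{-5/4}$. The remaining part has $L^{3/2}$ norm at most $(r^{5/8}\|a\|_2^2)^{2/3}\leq r^{-1/4}$, and we apply (\ref{smooth}) to it.

\noindent
(2) {\it Estimates for $u$.} Let $\|f\|_1=\|g\|_\infty=1$. Let $m=\varphi/\hat\psi$, and let $R=R_0$ be the kernel of Lemma \ref{wiener}. On $[1/2,2]$ we have $Vu=(1+R)VG_0(\tau\lam)f$. By (\ref{mK}),
\begin{equation}\label{Y}
\|mVu\|_{L^1(\R^3;\A)}+\|m'Vu\|_{L^1(\R^3;\A)}\leq C .
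\end{equation}
Differentiation of (\ref{u}) gives
\[
m\,\partial_\lam u=(1+R^t)\big(\tau G_0'(\tau\lam)(mf)-G_0'(\lam)(mVu)\big).
\]
As in \cite{RS,BG}, the derivative removes the singularity of the kernel: $G_0'(\lam)$ has kernel $ie^{i\lam|x-y|}/4\pi$, and so $G_0'(\pm\lam)$ map $L^1(\R^3;\A)$ to $L^\infty(\R^3;\A)$. Therefore
\begin{equation}\label{X}
\|m\,\partial_\lam u\|_{L^\infty(\R^3;\A)}\leq C .
\end{equation}

\noindent
(3) {\it Proof of} (\ref{L1}). By (\ref{u}), $\la Z_{0,a}f,g\ra$ is the difference of two expressions of the form
\[
J(h)=\int\la a\,G_0(\pm\lam)h(\lam),\,G_0(\s\lam)g\ra\,\hat\psi(\lam)\lam\,d\lam ,
\]
with $h=mf$ and $h=mVu$. By (\ref{Gam}),
\[
\int e^{i\lam t}\Gamma(t,z)\,dt=-i\lam\hat\psi(\lam)G_0(\lam)g(z).
\]
So Parseval's formula in $\lam$ gives
\[
J(h)=\frac{i\s}2\iint\check h(\rho,w)\left(\int\frac{a(z)}{|z-w|}\,\Gamma\big(-\s(\rho\pm|z-w|),z\big)\,dz\right)d\rho\,dw .
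\]
By Lemma \ref{delay},
\[
|J(h)|\leq CL\int\big(\|h(\cdot,w)\|_\A+N(w)\|\partial_\lam h(\cdot,w)\|_\A\big)\,dw .
\]
For $h=mf$ this is at most $CL$, since $N\leq C$. For $h=mVu$ we write $\partial_\lam h=m'Vu+Vm\,\partial_\lam u$. The terms containing $h$ and $m'Vu$ are at most $CL$ by (\ref{Y}). The last term is at most $CL\int|V|N\,dw\leq CL^2$ by (\ref{X}) and (\ref{N}). This proves (\ref{L1}). \qed

\section{$L^p$-boundedness for potentials in $L^{3/2}$}

We use the Fefferman--Phong inequality (\cite{Fe}): if $1<s<3/2$ and $\int_{B(c,r)}|V|^sdx\leq r^{3-2s}$ for all balls, then $\|V\|_\Fg\leq C_s$.

\begin{lemma}\label{factor}
Let $0<\theta<2/3$ and $V\in L^{3/2}$. There are $A_0,A_1\geq0$ such that
\[
|V|=A_0^{1-\theta}A_1^\theta,\qquad\|A_0\|_\Fg+\|A_1\|_\Bg\leq C_\theta\|V\|_{3/2}.
\]
\end{lemma}

\begin{proof}
Assume $\|V\|_{3/2}=1$. Since $1-\theta/2>2/3$, we can take $s>1$ so close to $1$ that the number $t$ defined by
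\[
\frac1t=\frac{1-\theta}s+\frac\theta2
\]
satisfies $s<t<3/2$. For a dyadic cube $Q$ of side $\ell_Q$ put
\[
\nu(Q)=\int_Q|V|^tdx,\qquad\beta(Q)=\ell_Q^{2-3/t}\nu(Q)^{1/t},
\]
and define
\[
P(x)=\sup_{Q\ni x}\ \ell_Q^{2s-3}\nu(Q).
\]
Then $0<P<\infty$ almost everywhere. For small cubes this follows from Lebesgue's differentiation theorem, and for large ones from $\nu(Q)\leq\ell_Q^{3-2t}$. With $\kappa=(1-\theta)/(s\theta)$, set
\[
A_0=\big(|V|^t/P\big)^{1/s},\qquad A_1=|V|^{t/2}P^\kappa .
\]
Then $A_0^{1-\theta}A_1^\theta=|V|$.

\noindent
(1) By the definition of $P$, $\int_QA_0^s\,dx\leq\ell_Q^{3-2s}$ for every dyadic cube. A ball is covered by eight dyadic cubes of comparable size, so $\|A_0\|_\Fg\leq C$.

\noindent
(2) Up to a null set, we can partition $\R^3$ into measurable sets $E_Q\subset Q$ such that $P\leq2\ell_Q^{2s-3}\nu(Q)$ on $E_Q$. The exponents satisfy
\[
\kappa+\frac12=\frac1{t\theta},\qquad\frac12+(2s-3)\kappa=\frac1\theta\Big(2-\frac3t\Big).
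\]
Hence
\[
\|A_1\|_\Bg\leq C\sum_Q\ell_Q^{1/2}\|A_1\|_{L^2(E_Q)}\leq C\sum_Q\beta(Q)^\gamma,\qquad\gamma=\frac1\theta>\frac32 .
\]

\noindent
(3) The last sum is bounded. This fact is familiar from refined Strichartz estimates (\cite{MVV,BV}), and the proof is short. Define $\beta_1(Q)$ and $\beta_2(Q)$ like $\beta(Q)$, but with the integral restricted to $|V|>\ell_Q^{-2}$ and to $|V|\leq\ell_Q^{-2}$ respectively. Then $\beta\leq\beta_1+\beta_2$. Let $\ell$ run over the powers of $2$. Since $t<3/2$,
\[
\sum_Q\beta_1(Q)^t=\int|V|^t\sum_{\ell>|V|^{-1/2}}\ell^{2t-3}\,dx\leq C\int|V|^{3/2}dx=C .
\]
As $\gamma>t$, also $\sum\beta_1(Q)^\gamma\leq C$. By H\"older's inequality, and since $\gamma>3/2$,
\[
\sum_Q\beta_2(Q)^\gamma\leq\int|V|^\gamma\sum_{\ell\leq|V|^{-1/2}}\ell^{2\gamma-3}\,dx\leq C\int|V|^{3/2}dx=C .\qedhere
\]
\end{proof}

\paragraph{Completion of the proof of Proposition \ref{main} and Theorem \ref{th1}.}
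The condition $6/5<p<6$ means $|1/p-1/2|<1/3$. So there are $0<\theta<2/3$ and $1<q<\infty$ such that
\[
\frac1p=\frac{1-\theta}2+\frac\theta q .
\]
Let $\delta$ be the number given by Lemma \ref{stab} for $V$. Write $V=V^\flat+V^\sharp$ with $V^\flat\in C_0^\infty$, and factor $|V^\sharp|=A_0^{1-\theta}A_1^\theta$ by Lemma \ref{factor}. We take $\|V^\sharp\|_{3/2}$ so small that $U=4A_0+2A_1$ satisfies $\|U\|_\Fg\leq\delta$.

Where $V^\sharp(x)\neq0$, let $n(x)$ be the integer with $2^{n(x)}\leq A_1(x)/A_0(x)<2^{n(x)+1}$. Put $n(x)=0$ elsewhere, and define
\[
V_z=V^\flat+2^{(z-\theta)n}V^\sharp,\qquad0\leq{\rm Re}\,z\leq1 .
\]
Then $V_\theta=V$. Moreover $2^{-\theta n}|V^\sharp|\leq2A_0$ and $2^{(1-\theta)n}|V^\sharp|\leq A_1$, so that $|V_z-V|\leq U$ on the whole strip. By Lemma \ref{stab}, every $V_z$ is regular on $I$, and $Z_{V_z}$ is an analytic family of operators which is uniformly bounded in $L^2$.

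On the line $z=1+iy$ the potential $V_z$ belongs to $\Bg$. It is periodic in $y$. It is also continuous in $y$ with values in $\Bg$, by dominated convergence in a block decomposition of $2^{(1-\theta)n}V^\sharp$. Thus $\{V_{1+iy}\colon y\in\R\}$ is compact in $\Bg$, and Proposition \ref{block} gives
\[
\sup_{y\in\R}\|Z_{V_{1+iy}}\|_{\Bb(L^q)}<\infty .
\]
Stein's interpolation theorem (\cite{St}), with $L^2$ on ${\rm Re}\,z=0$ and $L^q$ on ${\rm Re}\,z=1$, shows that $Z_V=Z_{V_\theta}$ is bounded in $L^p$. This proves Proposition \ref{main}, and Theorem \ref{th1} follows from (\ref{stat}). \qed

\begin{footnotesize}
\begin{thebibliography}{99}
\bibitem{Ag} S. Agmon, Spectral properties of Schr\"odinger operators and scattering theory, Ann. Scuola Norm. Sup. Pisa (4) {\bf 2} (1975), 151--218.
\bibitem{Be} M. Beceanu, Structure of wave operators for a scaling-critical class of potentials, Amer. J. Math. {\bf 136} (2014), 255--308.
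\bibitem{BG} M. Beceanu and M. Goldberg, Schr\"odinger dispersive estimates for a scaling-critical class of potentials, Comm. Math. Phys. {\bf 314} (2012), 471--481.
\bibitem{BS1} M. Beceanu and W. Schlag, Structure formulas for wave operators, Amer. J. Math. {\bf 142} (2020), 751--807.
\bibitem{BS2} M. Beceanu and W. Schlag, Structure formulas for wave operators under a small scaling invariant condition, J. Spectr. Theory {\bf 9} (2019), 967--990.
\bibitem{BV} P. B\'egout and A. Vargas, Mass concentration phenomena for the $L^2$-critical nonlinear Schr\"odinger equation, Trans. Amer. Math. Soc. {\bf 359} (2007), 5257--5282.
\bibitem{CMY} H. Cheng, C. Miao and X. Yao, Endpoint mapping properties of wave operators for Schr\"odinger operators in dimensions $n\geq3$, arXiv:2610.00869.
\bibitem{EGG} M. B. Erdo\u{g}an, M. Goldberg and W. R. Green, Counterexamples to $L^p$ boundedness of wave operators for classical and higher order Schr\"odinger operators, arXiv:2206.12929.
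\bibitem{Fe} C. Fefferman, The uncertainty principle, Bull. Amer. Math. Soc. {\bf 9} (1983), 129--206.
\bibitem{GV} M. Goldberg and M. Visan, A counterexample to dispersive estimates for Schr\"odinger operators in higher dimensions, Comm. Math. Phys. {\bf 266} (2006), 211--238.
\bibitem{He} S. Helgason, {\it Geometric Analysis on Symmetric Spaces}, Amer. Math. Soc., 1994.
\bibitem{IJ} A. D. Ionescu and D. Jerison, On the absence of positive eigenvalues of Schr\"odinger operators with rough potentials, Geom. Funct. Anal. {\bf 13} (2003), 1029--1081.
\bibitem{IS} A. D. Ionescu and W. Schlag, Agmon--Kato--Kuroda theorems for a large class of perturbations, Duke Math. J. {\bf 131} (2006), 397--440.
\bibitem{Ka} T. Kato, Wave operators and similarity for some non-selfadjoint operators, Math. Ann. {\bf 162} (1966), 258--279.
\bibitem{MSZ} C. Miao, X. Su and J. Zheng, The $W^{s,p}$-boundedness of stationary wave operators for the Schr\"odinger operator with inverse-square potential, arXiv:2110.01969.
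\bibitem{MVV} A. Moyua, A. Vargas and L. Vega, Restriction theorems and maximal operators related to oscillatory integrals in $\R^3$, Duke Math. J. {\bf 96} (1999), 547--574.
\bibitem{RY} Rakesh and T. Yuan, Recovering initial values from light cone traces of solutions of the wave equation, arXiv:1801.08818.
\bibitem{RS} I. Rodnianski and W. Schlag, Time decay for solutions of Schr\"odinger equations with rough and time-dependent potentials, Invent. Math. {\bf 155} (2004), 451--513.
\bibitem{St} E. M. Stein, Interpolation of linear operators, Trans. Amer. Math. Soc. {\bf 83} (1956), 482--492.
\bibitem{Yaf} D. R. Yafaev, {\it Mathematical Scattering Theory: General Theory}, Amer. Math. Soc., 1992.
\bibitem{Y1} K. Yajima, The $W^{k,p}$-continuity of wave operators for Schr\"odinger operators, J. Math. Soc. Japan {\bf 47} (1995), 551--581.
\bibitem{Y2} K. Yajima, Remarks on $L^p$-boundedness of wave operators for Schr\"odinger operators with threshold singularities, Doc. Math. {\bf 21} (2016), 391--443.
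\bibitem{Y3} K. Yajima, On wave operators for Schr\"odinger operators with threshold singularities in three dimensions, arXiv preprint, June 2016.
\end{thebibliography}
\end{footnotesize}

\end{document}
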